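# The Liouville quantum gravity metric from random matrix dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(U_t)$ be a stationary Brownian motion on $U(N)$ and let $a>0$. We prove that, for every $\gamma\in(0,2)$, the Riemannian distance on the cylinder with length element
$$N^{1-\xi Q}\,\big|\det(U_t-e^{i\theta-a/N})\big|^{\sqrt2\,\xi}\,\sqrt{dt^2+d\theta^2}$$
converges to a constant multiple of the $\gamma$-Liouville quantum gravity metric, where $\xi$ and $Q$ are the usual exponents. The convergence is joint with that of the area measure, which is due to Bourgade and Falconet. Thus the characteristic polynomial generates Liouville quantum gravity as a metric measure space. The metric converges for circular Dyson Brownian motion at every inverse temperature $\beta>0$, and it degenerates when $a=0$.

The proof shows that, down to the scale of the eigenvalue spacing, the characteristic polynomial responds to distant noise only through a Weyl factor and a small change of coordinates. A renormalization argument turns this property into convergence of distances.

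## 1. Introduction

For $\gamma\in(0,2)$, Liouville quantum gravity (LQG) is the random geometry with formal metric tensor $e^{\gamma h}(dx^2+dy^2)$, where $h$ is a Gaussian free field (GFF). Its area measure $\mu_h$ is Kahane's Gaussian multiplicative chaos [Kah]. Its distance $D_h$ was constructed by Ding, Dubédat, Dunlap and Falconet [DDDF] and by Gwynne and Miller [GM1], as the limit of Liouville first passage percolation:
$$D_h(u,v)=\lim_{\varepsilon\to0}\ \mathfrak a_\varepsilon^{-1}\inf_{P:u\to v}\int_Pe^{\xi h_\varepsilon}|dz|,\qquad \xi=\frac{\gamma}{d_\gamma}.$$
Here $h_\varepsilon$ is a heat kernel mollification, $\mathfrak a_\varepsilon$ is a median distance, and $d_\gamma$ is the fractal dimension of LQG [DG1]. We write $Q=2/\gamma+\gamma/2$. For $\gamma=\sqrt{8/3}$ one has $d_\gamma=4$, and $D_h$ is the metric of Miller and Sheffield [MS], which describes the scaling limit of uniform planar maps [LG, Mie]. Convergence of Fortuin–Kasteleyn and spanning-tree maps to LQG metric spaces has recently been announced [OA].

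Bourgade and Falconet [BF] discovered that the measure $\mu_h$ arises from the characteristic polynomial of the unitary Brownian motion. We show that the same polynomial produces the distance. Let $(U_t)_{t\in\mathbb R}$ be the stationary Brownian motion on $U(N)$, normalized as in [BF]. On the cylinder $\mathcal C=\mathbb R\times\mathbb R/2\pi\mathbb Z$, define
$$D_N(u,v)=\inf_{P:u\to v}\int_P\big|\det(U_t-e^{i\theta-a/N})\big|^{\sqrt2\xi}|dz|,\qquad 
\mu_N=\frac{|\det(U_t-e^{i\theta})|^{\sqrt2\gamma}}{\mathbb E|\det(U_t-e^{i\theta})|^{\sqrt2\gamma}}\,dt\,d\theta,$$
where $z=(t,\theta)$ and the infimum is over rectifiable paths. The GFF on $\mathcal C$ is the centered Gaussian field with covariance
$$\mathbb E\,h(t,\theta)h(t',\theta')=\sum_{k\ge1}\frac{e^{-k|t-t'|}}{k}\cos k(\theta-\theta').\tag{1.1}$$
It is $\sqrt2$ times the field of [BF]. We normalize $\mu_h$ so that its mean is Lebesgue measure.

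**Theorem 1.1.** *For every $\gamma\in(0,2)$ and $a>0$ there is a constant $\mathfrak c\in(0,\infty)$ such that*
$$\big(N^{1-\xi Q}D_N,\ \mu_N\big)\longrightarrow(\mathfrak c\,D_h,\ \mu_h)$$
*in distribution, where $h$ is the GFF on $\mathcal C$. The metrics converge locally uniformly and the measures converge vaguely.*

In particular, each compact piece $[t_0,t_1]\times\mathbb R/2\pi\mathbb Z$, with the restricted metric and measure, converges in the Gromov–Hausdorff–Prokhorov sense. For $\gamma=\sqrt{8/3}$ the exponents are explicit: the length element
$$N^{1/6}\,\big|\det(U_t-e^{i\theta-a/N})\big|^{1/\sqrt3}\,|dz|$$
gives in the limit a surface with the local geometry of the Brownian map.

The link between characteristic polynomials and multiplicative chaos began with Webb [Web], and was developed on the circle in [NSW, LN]. In dimension two, [BF] was followed by results for Hermitian dynamics [Kel], normal matrices [BDHK] and matrices with independent entries [CiL]. All these works concern measures. To our knowledge, neither the order of magnitude nor the tightness of the distances was known for any random matrix model.

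There is a reason for this gap. Joint moments of the characteristic polynomial determine the limiting measure, but they say little about an infimum over paths. In fact, Ding and Zhang [DZ] showed that the distance exponent is not universal even among log-correlated *Gaussian* fields. Moreover, at distance $a/N$ from the circle the determinant sees individual eigenvalues, so $D_N$ is not a small perturbation of a metric built from a mollified GFF. Finally, Theorem 1.1 has a pure power normalization. For Liouville first passage percolation, Ding and Gwynne [DG2] determined $\mathfrak a_\varepsilon$ up to polylogarithmic factors and predicted a pure power.

**1.1. Arbitrary temperature.** The proof uses no determinantal structure. For $\beta>0$, consider the stationary circular Dyson Brownian motion
$$d\theta_j=\frac1N\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}{2}\,dt+\frac{2}{\sqrt{\beta N}}\,dB_j,\qquad 1\le j\le N.\tag{1.2}$$
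This equation has a unique strong solution, with locally integrable drift, for every $\beta>0$ [CéL, Theorem 3.1]. It is reversible with respect to the circular $\beta$-ensemble. For $\beta=2$ it describes the eigenvalues of $U_t$. Its Gaussian fluctuations were found by Spohn [Spo]. Put
$$Z_t(w)=\prod_{j=1}^N(e^{i\theta_j(t)}-w),\qquad D_N(u,v)=\inf_{P:u\to v}\int_P\big|Z_t(e^{i\theta-a/N})\big|^{\sqrt\beta\,\xi}|dz|.$$

**Theorem 1.2.** *Let $\beta>0$, $a>0$ and $\gamma\in(0,2)$. There are a constant $\mathfrak c=\mathfrak c(\beta,a,\gamma)\in(0,\infty)$ and a coupling of the processes (1.2) with a GFF $h$ on $\mathcal C$ such that*
$$N^{1-\xi Q}D_N\longrightarrow\mathfrak c\,D_h$$
*in probability, locally uniformly. In this coupling, for each $t$, each Fourier coefficient of $\theta\mapsto\sqrt\beta\log|Z_t(e^{i\theta})|$ converges in probability to the corresponding coefficient of $h(t,\cdot)$.*

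The condition $a>0$ cannot be removed. This is a difference between the metric and the measure.

**Proposition 1.3.** *If $a=0$, then for every $N$ any two points on the same eigenvalue trajectory are at $D_N$-distance zero.*

**1.2. Outline.** We build the particles and the free field from the same space-time white noise, and compare the two resulting metrics.

*Locality.* Suppose that two particle systems, possibly of different sizes, share their noise in a large square. In Section 3 we show that, after a change of coordinates close to the identity, their log-characteristic polynomials differ in that square by the difference of their free fields, up to a uniformly small error. We use the method of characteristics, as in [HL, AL, BF], and the parabolic equation for coupled Dyson motions from [BEYY]. The passage from local averages to individual particles by a maximum principle follows an idea in [Bou].

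*Renormalization.* In Section 4 we measure the additive error in a Lipschitz bound between the two metrics. By locality, the errors in distant squares are controlled by independent variables, which are also independent of the coarse field. Since $Q>2$, a suitable moment of the error contracts as the scale grows, while the Lipschitz constant changes by a summable amount. The induction is in the spirit of multiscale analysis [FS]. It can be started at a fixed scale simply by taking a very large Lipschitz constant, so it needs no precise information about microscopic distances.

*Identification.* In Section 5 we show that a mesoscopic subsequential limit satisfies the axioms of [GM1], and hence equals $\mathfrak cD_h$. In Section 6 we run the renormalization a second time, starting from the sharp constant $\mathfrak c$. This carries the same constant to all larger scales and proves the theorems.

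## 2. Preliminaries

**Basic notations.** We write $\Lambda_r(z)=z+(-r,r)^2$ and $\Lambda_r=\Lambda_r(0)$. Constants $C,c$ may depend on $\beta,a,\gamma$ and on fixed exponents. An event holds *with overwhelming probability* in a parameter $n$ if its complement has probability $O(n^{-K})$ for every $K$. We write $Y\prec y$ if, for every $\varepsilon>0$, we have $|Y|\le N^\varepsilon y$ with overwhelming probability in $N$, simultaneously over the stated range of variables.

A metric is *continuous* if it induces the Euclidean topology. For a continuous length metric $d$, we write $\operatorname{len}(P;d)$ for the length of a path $P$, and $d(u,v;V)$ for the infimum of lengths of paths in $V$ from $u$ to $v$. For continuous $f$, the metric $e^f\cdot d$ is obtained by weighting $d$-length by $e^f$. The following standard lemma is proved in the Appendix.

**Lemma 2.1.** *Let $d_n\to d$ locally uniformly, all being continuous length metrics on the plane. Let $V\Subset V'$ be open sets, and let $f_n\to f$ locally uniformly be continuous functions on $V'$. Let $u_n,v_n\in V$ converge to $u,v$. Then*
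$$(e^f\cdot d)(u,v;V')\le\liminf_n\,(e^{f_n}\cdot d_n)(u_n,v_n;V).$$
*If $u,v\in V$, then also $\limsup_n(e^{f_n}\cdot d_n)(u_n,v_n;V)\le(e^f\cdot d)(u,v;V)$.*

**2.1. The dynamics in microscopic units.** We multiply space and time by $N$, so that $x_j(t)=N\theta_j(t/N)$, and we extend the labels to $\mathbb Z$ by $x_{j+N}=x_j+2\pi N$. Let $W$ be a white noise on $\mathbb R\times\mathbb R/2\pi N\mathbb Z$, regarded as a periodic noise on the plane. Put $I_j=[2\pi j-\pi,2\pi j+\pi)$ and $dB_j=(2\pi)^{-1/2}W(dt\times I_j)$. With the sum taken symmetrically about $j$, equation (1.2) becomes
$$dx_j=\sum_{k\in\mathbb Z\setminus\{j\}}\frac{2}{x_j-x_k}\,dt+\frac2{\sqrt\beta}\,dB_j.\tag{2.1}$$
Start at time $-T$, where $T=N(\log N)^2$, from an equilibrium configuration $0\le x_1<\dots<x_N<2\pi N$ independent of $W$. The process is extended to earlier times by stationarity, and this extension plays no role.

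We call $(x,W)$ a *standard system of size $N$*. A *system* is a translate of a standard system by a point $(t_0,2\pi j_0)$ with $j_0\in\mathbb Z$ and $|t_0|\le N\log N$. Its particles are $x_{j+j_0}(t_0+\cdot)-2\pi j_0$.

For $\operatorname{Im}\zeta>0$, set
$$\mathfrak f(\zeta)=\log(1-e^{i\zeta/N}),\qquad H_t(\zeta)=\sum_{j=1}^N\mathfrak f(\zeta-x_j(t)),\qquad X(t,x)=\sqrt\beta\operatorname{Re}H_t(x+ia).$$
We will use the identities
$$\mathfrak f'(\zeta)=-\frac iN\sum_{k\ge1}e^{ik\zeta/N}=\frac{1}{2N}\Big(i+\cot\frac\zeta{2N}\Big)=\frac i{2N}+\sum_{n\in\mathbb Z}\frac1{\zeta+2\pi Nn}.\tag{2.2}$$
The metric of the system, denoted by $d$, has length element $e^{\xi X}|dz|$. On the cylinder, $d(Nu,Nv)=ND_N(u,v)$.

**Lemma 2.2.** *In a standard system, for $j\in\mathbb Z$ and $s,t\in[-T,T]$ with $|t-s|\le1$,*
$$x_j(t)-2\pi j\prec1,\qquad x_j(t)-x_j(s)\prec|t-s|^{1/3}.$$
*Moreover, for every $k>0$ we have $\mathbb E\sup_{\Lambda_N}e^{kX}\le C_kN^{C_k}$.*

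*Proof.* After a uniformly random cyclic relabeling, the labeled process on the circle is stationary and reversible. Write (2.1) for this process and for its time reversal, and subtract. The drifts cancel, so the increments of $x_j$ are $\beta^{-1/2}$ times the sum of the increments of a forward and a backward Brownian motion. This is the Lyons–Zheng decomposition [LZ]. Hence, on any unit time interval, the largest $\frac13$-Hölder seminorm of the $x_j$ exceeds $y$ with probability at most $CNe^{-cy^2}$. This gives the second estimate.

For real $x,k'$ and $k\ge0$, the Morris integral [For, Chapter 4] states that
$$\mathbb E\,e^{k\operatorname{Re}H_t(x)+k'\operatorname{Im}H_t(x)}=\prod_{j=0}^{N-1}\frac{\Gamma(1+\beta j/2)\,\Gamma(1+\beta j/2+k)}{|\Gamma(1+\beta j/2+(k+ik')/2)|^2}\le C_{k,k'}N^{C_{k,k'}}.\tag{2.3}$$
The increments of $\operatorname{Im}H_t$ along the real line are, up to sign, $\pi$ times the centered particle counts. Markov's inequality and a union bound over $x\in 2\pi\mathbb Z$ in one period give $x_j(t)-x_l(t)-2\pi(j-l)\prec1$ at each fixed time.

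Let $\bar v(t)$ be the average of $x_j(t)-2\pi j$ over a period. Then $\bar v(-T)\prec1$, and $\bar v$ evolves as a Brownian motion with variance $4/(\beta N)$ per unit time. The first estimate follows at fixed times, and then at all times by the second estimate.

Finally, $\operatorname{Re}H_t(x+ia)$ is a Poisson average of the boundary values of $\operatorname{Re}H_t$. Jensen's inequality and (2.3) therefore give a polynomial bound on $\mathbb Ee^{kX(z)}$. Since $|\mathfrak f'|\le 1/a$ on $\operatorname{Im}\zeta=a$, the oscillation of $X$ on a square of side $N^{-3}$ is at most $C$ times one plus the largest Hölder seminorm. Apply the Cauchy–Schwarz inequality and sum over such squares. $\square$

**2.2. The free field of a system.** For $\operatorname{Im}\zeta>0$, define
$$G_t(\zeta)=-\sqrt{2/\pi}\int_{s<t}\int_{\mathbb R/2\pi N\mathbb Z}\mathfrak f'(\zeta+i(t-s)-y)\,W(ds,dy).$$
Put
$$h(t,x)=\operatorname{Re}G_t(x+i0),\qquad g_r(t,x)=\operatorname{Re}G_{t-r}(x+ir),$$
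where $h$ is a distribution. The function $g_r(t,x)$ is the part of $h(t,x)$ that comes from the noise before time $t-r$.

The first series in (2.2) shows that $h(N\cdot)$ has covariance (1.1), and that $g_r(N\cdot)$ has the same covariance with an extra factor $e^{-2kr/N}$ in the $k$-th term. Consequently, for $r\le r'\le N$ and $z'\in\Lambda_r(z)$,
$$\operatorname{Var}(g_r(z)-g_{r'}(z))\le\log\frac{r'}r,\quad \operatorname{Var}(g_r(z)-g_r(z'))\le C,\quad \operatorname{Var}g_r(z)\le\log\frac Nr+C.\tag{2.4}$$

We also allow a noise of size $N=\infty$, that is, a white noise $\mathsf W$ on the plane. In this case $\mathfrak f'(\zeta)=1/\zeta$, and only differences of $G$ are defined. We fix the constant by $G_{-1}(i)=0$, and denote the resulting fields by $\mathsf h[\mathsf W]$ and $\mathsf g_r$. Thus $\mathsf g_1(0)=0$. The kernel of $\mathsf h$ is $-\sqrt{2/\pi}\,\mathbf 1_{t>0}\,x/(t^2+x^2)$. Its Fourier transform has squared modulus $2\pi/|k|^2$, so $\mathsf h[\mathsf W]$ is a whole-plane GFF.

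**Lemma 2.3.** *Fix $\vartheta<1$. Let $W,\widetilde W$ be white noises of sizes in $[10R,\infty]$ that agree on $\Lambda_R$. Then $(t,x,\eta)\mapsto(\widetilde G-G)_t(x+i\eta)$ extends continuously to $\Lambda_R\times[0,R]$. On any given subset of $\Lambda_{\vartheta R}\times[0,R]$ of diameter at most $r$, its oscillation exceeds $y\sqrt{r/R}$ with probability at most $Ce^{-cy^2}$.*

*Proof.* Subtract from both fields the integral of the common noise over $\Lambda_R$ against the kernel for $N=\infty$. Consider either remainder, and let $\omega=\zeta+i(t-s)-y$ with $|y|\le\pi N$. By (2.2), its kernel and the derivative of that kernel are $O(N^{-1})$ and $O(N^{-2})$ for $(s,y)\in\Lambda_R$. Outside $\Lambda_R$ they are $O(|\omega|^{-1})$ and $O(|\omega|^{-2})$, and there $|\omega|\ge(1-\vartheta)R$.

Move $(t,x,\eta)$ by a distance $\delta$. The change in the kernel contributes $O(\delta^2/R^2)$ to the variance of the increment. The additional time strip contributes $O(\delta/R)$. Hence the increment has variance at most $C\delta/R$. Dudley's entropy bound and Gaussian concentration finish the proof. $\square$

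**2.3. The LQG metric.** A *weak $\gamma$-LQG metric* is a measurable map $g\mapsto D_g$ from distributions on the plane to continuous metrics, with the following properties. In I–IV, $g$ is any whole-plane GFF plus a possibly random continuous function.

- **I.** Almost surely, $D_g$ is a length metric.
- **II.** For each open set $V$, the metric $D_g(\cdot,\cdot;V)$ is almost surely determined by $g|_V$.
- **III.** Almost surely, $D_{g+f}=e^{\xi f}\cdot D_g$ for all continuous $f$.
- **IV.** For each $z$, almost surely $D_{g(\cdot+z)}=D_g(\cdot+z,\cdot+z)$.
- **V.** If $g$ is a whole-plane GFF, with average $g^{(r)}$ on the circle of radius $r$ about $0$, then the metrics $r^{-\xi Q}e^{-\xi g^{(r)}}D_g(r\cdot,r\cdot)$, $r>0$, are tight, and their subsequential limits are continuous metrics.

We use two results.

**Uniqueness** [GM1, Theorem 1.2 and Section 1.4]. Such a map exists, and it is unique up to a deterministic positive factor. We fix one choice. For each $r>0$ it satisfies $D_g(r\cdot,r\cdot)=r^{\xi Q}D_{g(r\cdot)}$ almost surely.

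**Moments** [DFGPS, Theorems 1.8 and 1.9]. Let $h^\circ$ be the whole-plane GFF with zero average on the unit circle. Let $V$ be open and connected, and let $K_1,K_2\subset V$ be disjoint compact connected sets that are not points. Then $D_{h^\circ}(K_1,K_2;V)$ has finite moments of all real orders, and $\sup_{u,v\in K_1}D_{h^\circ}(u,v;V)$ has a finite $q$-th moment whenever $\xi q<4/\gamma$.

By Lemma 2.3, the field $h$ of a system is locally a whole-plane GFF plus a continuous function. Properties II and III therefore define a length metric $D=D_h$, as in [GM1, Remark 1.5]. If two noises agree on a square, the corresponding lengths in that square differ by the Weyl factor $e^{\xi(\tilde h-h)}$.

The natural unit of distance at scale $\ell$ is
$$w_\ell(z)=\ell^{\xi Q}e^{\xi g_\ell(z)}.$$
We call an exponent $q$ *allowed* if $\gamma<\xi q<4/\gamma$. For such $q$,
$$p=p(q):=\tfrac14\big(\xi Qq-\tfrac12\xi^2q^2-2\big)>0.\tag{2.5}$$

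**Lemma 2.4.** *Let $q$ be allowed, $\ell\ge10^4$ and $N\ge100\ell$. Put $\widehat D=D/w_\ell(0)$. The following bounds are uniform in $\ell$ and $N$.*

1. *The variable $\sup_{u,v\in\Lambda_\ell}\widehat D(u,v;\Lambda_{2\ell})$ has a bounded $q$-th moment.*
2. *Fix $\kappa>0$. With overwhelming probability in $\lambda$, every crossing of the annulus $\Lambda_{\ell/4}\setminus\overline\Lambda_{\ell/8}$ has $\widehat D$-length at least $\lambda^{-\kappa}$, and some loop in this annulus separating its boundaries has $\widehat D$-length at most $\lambda^\kappa$.*
3. *The variable $\omega_\ell=\sup\{\widehat D(u,v;\Lambda_{2\ell}):u,v\in\Lambda_\ell,\ |u-v|\le\sqrt\ell\}$ satisfies $\mathbb E\,\omega_\ell^q\le C\ell^{-p}$.*

*Proof.* By Lemma 2.3 with $R=10\ell$, we can write $h(\ell\cdot)-g_\ell(0)=h^\circ+f$ on $\Lambda_5$, where $\sup|f|$ has uniformly Gaussian tails. The first two claims follow from scaling, the moment bounds and Hölder's inequality. The loop is made of four rectangle crossings.

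For the third claim, let $\delta=\ell^{-1/2}$. Choose $O(\delta^{-2})$ discs of radius $2\delta$, centered in $\Lambda_1$, such that any two points of $\Lambda_1$ at distance at most $\delta$ lie in one of them. The $D_{h^\circ}$-diameter of such a disc, inside the concentric disc of radius $3\delta$, equals
$$(3\delta)^{\xi Q}e^{\xi(A+A')}Y.$$
Here $A'$ is the average of $h^\circ$ on the concentric unit circle, and $A+A'$ is its average on the circle of radius $3\delta$. The variable $A$ is centered Gaussian with variance $\log(1/3\delta)$. The variable $Y$ is independent of $A$, and has a fixed law with all allowed moments finite.

Apply Hölder's inequality with an allowed $q_1>q$ to absorb $A'$ and $f$, and sum over the discs. This gives $\mathbb E\omega_\ell^q\le C\delta^{\xi Qq-\xi^2qq_1/2-2}$. For $q_1$ close to $q$, the exponent exceeds $2p$. $\square$

## 3. Locality of the characteristic polynomial

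**3.1. Gaussian approximation along characteristics.** Write $v_j=x_j-2\pi j$, and recall that $\bar v$ is the average of $v_j$ over a period.

**Lemma 3.1.** *Let $\eta\in[N^{1/40},N]$. In any system, for $|t|\le N\log N$ and $\operatorname{Im}\zeta=\eta$,*
$$H_t'(\zeta)\prec\frac1\eta,\qquad \sqrt\beta H_t(\zeta)-G_t(\zeta)\prec\frac1\eta,\qquad \sum_{j\in\mathbb Z}\frac{2\eta\,v_j(t)}{|\zeta-2\pi j|^2}-2\operatorname{Im}H_t(\zeta)-\bar v(t)\prec\frac1\eta.$$

*Proof.* It suffices to treat a standard system and $|t|\le T/2$. We have $\sum_{j=1}^N\mathfrak f(\zeta-2\pi j)=\log(1-e^{i\zeta})$, which is exponentially small in $\operatorname{Im}\zeta$, together with its derivatives. Expand around this lattice configuration using (2.2) and Lemma 2.2. For $|s|\le T$ and $\operatorname{Im}\zeta\ge N^{1/40}$, this gives
$$H_s'(\zeta)\prec\frac1{\operatorname{Im}\zeta},\qquad H_s''(\zeta)\prec\frac1{(\operatorname{Im}\zeta)^2},\qquad H_s(\zeta)+\sum_{j=1}^Nv_j(s)\mathfrak f'(\zeta-2\pi j)\prec\frac1{\operatorname{Im}\zeta}.$$
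The first bound is the first claim. The imaginary part of the last bound is the third claim.

Apply Itô's formula to $H$, and symmetrize the interaction term using the identity $(\cot B-\cot A)\cot(A-B)=1+\cot A\cot B$. The result is
$$dH_s=\Big(iH_s'-(H_s')^2+\big(\tfrac2\beta-1\big)H_s''\Big)ds-\frac2{\sqrt\beta}\sum_{j=1}^N\mathfrak f'(\zeta-x_j)\,dB_j.$$
Along $\zeta_s=\zeta+i(t-s)$, the term $iH'$ cancels. The other drift terms integrate to $\prec\int_0^\infty(\eta+s)^{-2}ds=1/\eta$. The initial value $H_{-T}(\zeta_{-T})$ is $O(Ne^{-T/2N})$. The contribution to $G_t(\zeta)$ of times before $-T$ is similarly negligible.

It remains to bound the integral against $W(ds,dy)$ of the adapted function equal to $\mathfrak f'(\zeta_s-x_j(s))-\mathfrak f'(\zeta_s-y)$ for $y\in I_j$. Stop when $\max_j|v_j|$ first exceeds $N^\varepsilon$. By (2.2), the stopped martingale has bracket at most
$$CN^{3\varepsilon}\int_0^\infty(\eta+s)^{-3}ds\le CN^{3\varepsilon}\eta^{-2}.$$
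The exponential martingale inequality proves the second claim at a fixed point $(t,\zeta)$. With overwhelming probability, both $H$ and $G$ have polynomially bounded $\frac13$-Hölder seminorms in $(t,\operatorname{Re}\zeta)$. A union bound over a polynomial net therefore makes the estimate simultaneous. $\square$

**3.2. Comparison at the microscopic scale.** In the next statement the coupling is arbitrary. In particular, the two systems need not be adapted to a common filtration.

**Proposition 3.2 (Locality).** *Fix $\vartheta<1$. Let $(x,W)$ and $(\tilde x,\widetilde W)$ be systems of sizes in $[10R,R^{10}]$ whose noises agree on $\Lambda_R$. With overwhelming probability in $R$, there is a diffeomorphism $\Phi$ of the plane such that*
$$|\Phi-\mathrm{id}|\le R^{1/5},\qquad \|\nabla\Phi-I\|\le R^{-1/5},\qquad \sup_{\Lambda_{\vartheta R}}\big|\widetilde X\circ\Phi-X-(\tilde h-h)\big|\le R^{-1/5}.$$
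*The conclusion also holds in the following variant: on $\Lambda_R$, the difference $\widetilde W-W$ is a deterministic function of size $O(1/R)$, and the law of $(\tilde x,\widetilde W)$ has a density bounded in $L^2$ with respect to the law of a system.*

*Proof.* Put $\eta=R^{1/4}$, $r=R^{1/2}$ and $\varphi=R^\varepsilon$, with $\varepsilon$ small. Fix $\vartheta'\in(\vartheta,1)$. The following hold with overwhelming probability.

- For $|t|\le R$, both systems satisfy the bounds of Lemmas 2.2 and 3.1, with $\prec$ replaced by a factor $\varphi$.
- For $|t|\le R$, both mean displacements $\bar v$ vary by at most $\varphi/\eta$ over time intervals of length $2r$.
- For every $z\in\Lambda_{\vartheta'R}$, the oscillation of $\widetilde G-G$ on $\Lambda_r(z)\times[0,\eta]$ is at most $\varphi/\eta$.

The last assertion follows from Lemma 2.3 and a union bound. In the variant, the change of measure preserves overwhelming probability. The difference of the two local integrals in the proof of Lemma 2.3 is then deterministic, and its oscillation on the sets above is $O(rR^{-1}\log R)$. So the three assertions still hold.

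The rest of the proof is deterministic. In expressions $\varphi^C$, the constant $C$ does not depend on $\varepsilon$.

*First step: local averages.* Put
$$u_j=\tilde x_j-x_j,\qquad \rho_m=\frac{2\eta}{(2\pi m)^2+\eta^2},\qquad \bar u_j=\sum_{k\in\mathbb Z}\rho_{j-k}u_k.$$
Then $|u_j|\le2\varphi$ and $\sum_m\rho_m=\coth(\eta/2)$. By Lemma 3.1 and the assertions above,
$$\operatorname{osc}\{\bar u_j(t):(t,2\pi j)\in\Lambda_r(z)\}\le C\varphi/\eta,\qquad z\in\Lambda_{\vartheta'R}.\tag{3.1}$$

*Second step: a maximum principle.* We claim that
$$|u_j(t)-\bar u_j(t)|\le\varphi^C/\eta,\qquad (t,2\pi j)\in\Lambda_{\vartheta'R}.\tag{3.2}$$
By symmetry it suffices to prove the upper bound at a given point $(t_1,2\pi j_1)$.

Inside $\Lambda_R$ the Brownian terms cancel. Thus $u_j$ is absolutely continuous there, and for almost every time
$$\dot u_j=\sum_{k\ne j}c_{jk}(u_k-u_j)+O(1/R),\qquad c_{jk}=\frac2{(x_j-x_k)(\tilde x_j-\tilde x_k)}\ge\frac{\rho_{j-k}}{2\eta}.$$
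The inequality follows from rigidity and $2\varphi\le\eta$. Hence
$$\dot u_j\le\frac1{2\eta}\sum_k\rho_{j-k}(u_k-u_j)+\sum_{k\ne j}c_{jk}(u_k-u_j)_++\frac CR.\tag{3.3}$$

The rates $c_{jk}$ can be arbitrarily large, so we use a barrier that is constant on clusters of particles. Divide $[t_1-r,t_1]$ into intervals of length $\varphi^{-3}$, the last one possibly shorter. At the start of each interval, cut $\mathbb Z$ into blocks at every gap with $x_{j+1}-x_j\ge4$. By rigidity, each block contains at most $\lceil\varphi\rceil$ labels. During the interval no particle moves by more than $1$. Therefore, for $j,k$ in different blocks,
$$|x_j-x_k|\ge\max(2,\,2\pi|j-k|-2\varphi)\ge(|j-k|+\varphi)/\varphi.\tag{3.4}$$
Let $\Psi_j$ be the maximum of $5\varphi\min(1,4\pi|k-j_1|/r)$ over the labels $k$ in the block of $j$. Then
$$|\Psi_k-\Psi_j|\le C\varphi\min\big(1,(|j-k|+\varphi)/r\big),\qquad 0\le\Psi_{j_1}\le C\varphi^2/r.\tag{3.5}$$
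When the blocks are updated, each $\Psi_j$ changes by at most $C\varphi^2/r$.

Consider
$$\mathsf m(t)=\sup_j\big(u_j(t)-\bar u_{j_1}(t_1)-\Psi_j(t)\big)_+\le5\varphi.$$
Only labels with $2\pi|j-j_1|<r/2$ can contribute. Thus $\mathsf m$ is absolutely continuous between updates. At almost every time when $\mathsf m>0$, its derivative is $\dot u_j$ for a maximizing label $j$. For this label, (3.1) bounds the first sum in (3.3) by $-\mathsf m+C\varphi/\eta$.

If $u_k>u_j$, then $0<u_k-u_j\le\Psi_k-\Psi_j$. So $k$ and $j$ lie in different blocks, and (3.4) and (3.5) give $u_k-u_j\le|x_k-x_j|/2$. It follows that $c_{jk}\le4/(x_j-x_k)^2$. The second sum in (3.3) is therefore at most
$$C\varphi^3\sum_{m\ge1}\frac{\min(1,(m+\varphi)/r)}{(m+\varphi)^2}\le\frac{\varphi^4}r.$$
Since $r=\eta^2$, we obtain $\dot{\mathsf m}\le-\mathsf m/(2\eta)+\varphi^C/r$ between updates. The updates add at most $C\varphi^5/r$ per unit time. Integrating,
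$$\mathsf m(t_1)\le5\varphi e^{-\eta/2}+\varphi^C\eta/r.$$
Together with (3.5), this proves (3.2).

*Third step: the change of coordinates.* Consider the function equal to $u_j(t)$ at points $(t,x)\in\Lambda_R$ with $x\in I_j$, and equal to zero outside $\Lambda_R$. Let $\sigma$ be its convolution with a standard mollifier at scale $r/2$. Set $\Phi(t,x)=(t,x+\sigma(t,x))$. Then $|\sigma|\le2\varphi$ and $|\nabla\sigma|\le C\varphi/r$, which gives the first two conclusions. For $(t,x)\in\Lambda_{\vartheta R}$, (3.1) and (3.2) imply
$$|\sigma(t,x)-u_j(t)|\le\varphi^C/\eta\qquad\text{whenever }|2\pi j-x|<r.\tag{3.6}$$

Integrating (2.2) from height $a$ to height $\eta$ gives
$$\operatorname{Re}H_t(x+ia)=\operatorname{Re}H_t(x+i\eta)+\frac{\eta-a}2-\sum_{j\in\mathbb Z}\chi(x-x_j),\qquad \chi(y)=\frac12\log\frac{y^2+\eta^2}{y^2+a^2}.$$
The function $\chi$ does not depend on the size of the system, and $|\chi'(y)|\le C\min\big((1+|y|)^{-1},\eta^2|y|^{-3}\big)$. Use (3.6) for nearby labels and $|\sigma-u_j|\le4\varphi$ for the others. This gives
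$$\sum_j|\chi(x+\sigma-\tilde x_j)-\chi(x-x_j)|\le\varphi^C/\eta.$$
On the other hand, Lemma 3.1 and the oscillation bound for $\widetilde G-G$ give
$$\sqrt\beta\operatorname{Re}\big(\widetilde H_t(x+\sigma+i\eta)-H_t(x+i\eta)\big)=(\tilde h-h)(t,x)+O(\varphi^C/\eta).$$
Taking $\varepsilon$ small proves the last conclusion. $\square$

## 4. Renormalization of distances

Call $N$ *admissible for $\ell$* if $\ell\ge10^4$ and $\ell^{3/2}\le N\le\ell^3$. We compare $D$ with $b\,d$, where $b>0$, in both directions. To treat the two directions together, put
$$(d_1,d_2)=(b\,d,\,D)\ \text{ for the sign }+,\qquad (d_1,d_2)=(D,\,b\,d)\ \text{ for the sign }-.$$
In a standard system of admissible size, define the *defect*
$$\Delta^\pm(\ell,b)=\frac1{w_\ell(0)}\sup_{u,v\in\Lambda_\ell}\big(d_1(u,v;\Lambda_{3\ell})-d_2(u,v;\Lambda_{2\ell})\big)_+.$$
Replacing $b$ by $be^{\mp\varepsilon}$ can only decrease $\Delta^\pm$.

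Fix an allowed $q$, let $p$ be given by (2.5), and put $\kappa=p/(4q)$. It is essential that the constants in Lemma 4.1 and Proposition 4.2 do not depend on $b$.

**4.1. Patching local comparisons.** Let $\lambda$ be large, let $\ell\ge\lambda$, and let $M$ be admissible for $\ell$. Put $R=\ell(\log\lambda)^6$. Consider a standard system $(x,W)$ of size $N\in[10R,R^{10}]$. Let $\mathcal Z$ be a set of at most $\lambda^3$ points of the lattice $2\pi\lfloor\ell/60\rfloor\mathbb Z^2$, with time coordinates at most $N\log N$ in absolute value. Note that the squares $\Lambda_{\ell/8}(z)$, as $z$ ranges over the whole lattice, cover the plane.

For each $z\in\mathcal Z$, sample a standard system $S^z$ of size $M$ from its conditional law given that its noise on $\Lambda_R$ equals $W(z+\cdot)$. Use independent extra randomness for each $z$. Define
$$Y_z=2\Delta^\pm(\ell,b)+4\omega_\ell,\qquad\text{computed in }S^z.$$
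Thus $Y_z$ depends only on $W|_{\Lambda_R(z)}$ and on its own extra randomness. Call $z$ *bad* if $Y_z>\lambda^{-2\kappa}$, and let $\nu$ be the number of bad points.

**Lemma 4.1.** *With overwhelming probability in $\lambda$, every path $P\subset\bigcup_{z\in\mathcal Z}\Lambda_{\ell/8}(z)$, with endpoints $u,v$, satisfies*
$$d_1\Big(u,v;\bigcup_{z\in\mathcal Z}\Lambda_{4\ell}(z)\Big)\le e^{1/\log\lambda}\operatorname{len}(P;d_2)+C\lambda^{3\kappa}(1+\nu)\max_{z\in\mathcal Z}w_\ell(z)Y_z.$$
*This holds both in the plane and on the cylinder.*

*Proof. First step: one square.* Put $\delta=(\log\lambda)^{-2}$. We show that, with overwhelming probability, for all $z\in\mathcal Z$ and all paths $P\subset\Lambda_{\ell/2}(z)$ from $u$ to $v$,
$$d_1(u,v;\Lambda_{4\ell}(z))\le e^{C\delta}\operatorname{len}(P;d_2)+w_\ell(z)Y_z.\tag{4.1}$$
Translate $z$ to $0$. Use primes for $S^z$, and hats for metrics divided by the unit $w_\ell(0)$ of their own system. By Lemma 2.3 with $y=\log\lambda$,
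$$\big|(h'-g'_\ell(0))-(h-g_\ell(0))\big|\le C\delta\quad\text{on }\Lambda_{5\ell}.$$
Let $\Phi$ be given by Proposition 3.2. It moves points by at most $\sqrt\ell$. For any path $P$ in $\Lambda_{5\ell}$, the lengths $\operatorname{len}(P;\widehat D)$ and $\operatorname{len}(P;\widehat D')$ agree up to a factor $e^{C\delta}$. So do the lengths $\operatorname{len}(P;\hat d)$ and $\operatorname{len}(\Phi P;\hat d')$.

For the sign $+$, we obtain
$$b\hat d(u,v;\Lambda_{4\ell})\le e^{C\delta}b\hat d'(\Phi u,\Phi v;\Lambda_{3\ell})\le e^{C\delta}\big(\operatorname{len}(P;\widehat D')+2\omega'_\ell+\Delta'\big).$$
For the sign $-$, we obtain
$$\widehat D(u,v;\Lambda_{4\ell})\le e^{C\delta}\big(\widehat D'(\Phi u,\Phi v;\Lambda_{3\ell})+2\omega'_\ell\big)\le e^{C\delta}\big(b\operatorname{len}(\Phi P;\hat d')+\Delta'+2\omega'_\ell\big).$$
Both imply (4.1). We also assume from now on that the events of Lemma 2.4(2) hold around every $z\in\mathcal Z$.

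*Second step: cutting the path.* We cut $P$ into successive pieces. Given the starting point of a piece, choose $z\in\mathcal Z$ such that $\Lambda_{\ell/8}(z)$ contains it.

- If $z$ is not bad, follow $P$ until it hits $\partial\Lambda_{\ell/4}(z)$.
- If $z$ is bad, follow $P$ until its last visit to $\overline\Lambda_{\ell/8}(z)$, and then until it hits $\partial\Lambda_{\ell/4}(z)$.

In either case, stop if $P$ ends. By uniform continuity there are finitely many pieces. Each bad point is used at most once.

Consider a piece for which $z$ is not bad and which reaches $\partial\Lambda_{\ell/4}(z)$. Every path with the same endpoints has $D$-length at least $\lambda^{-\kappa}w_\ell(z)$, whereas the error in (4.1) is at most $\lambda^{-2\kappa}w_\ell(z)$. One of $d_1,d_2$ is $D$. We can therefore absorb the error into the corresponding side of (4.1), at the cost of a factor $1+2\lambda^{-\kappa}$. If the last piece does not reach the boundary, we keep its error.

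Consider next a piece for which $z$ is bad. If it stays in $\overline\Lambda_{\ell/4}(z)$, apply (4.1). Otherwise it contains three non-overlapping subpaths $P_1,P_2,P_3$ of that closed square, defined as follows. The path $P_1$ runs from the starting point to the first visit to $\partial\Lambda_{\ell/4}(z)$. The path $P_2$ ends at the last visit to $\overline\Lambda_{\ell/8}(z)$, and starts at the preceding visit to $\partial\Lambda_{\ell/4}(z)$. The path $P_3$ is the remainder of the piece after $P_2$. Every path with the endpoints of $P_1$, or of $P_2$, meets the loop of Lemma 2.4(2).

If $d_2=D$, join $P_1$ to $P_2$ along the loop, and apply (4.1) to the resulting path. If $d_1=D$, apply (4.1) to each $P_i$, and then join the first two resulting paths along the loop. In both cases the additive error is at most
$$(3Y_z+2\lambda^\kappa)w_\ell(z)\le5\lambda^{3\kappa}w_\ell(z)Y_z,$$
because $z$ is bad.

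Sum over the pieces, and note that $e^{C\delta}(1+2\lambda^{-\kappa})\le e^{1/\log\lambda}$ for large $\lambda$. $\square$

**4.2. Contraction of the defect.**

**Proposition 4.2.** *Fix $q'>q$, $C_0>0$ and $\varepsilon>0$. There is $n_0$ such that the following holds for either sign and for all $n_1\ge n_0$, $s\ge1$ and $b>0$. Assume that*

1. *$\mathbb E\,\Delta^\pm(sn_1,b)^q\le n_1^{-p}$ for some admissible size;*
2. *$\mathbb E\,\Delta^\pm(sn,b)^{q'}\le C_0n^{C_0}$ for all real $n\ge n_1$ and all admissible sizes.*

*Then $\mathbb E\,\Delta^\pm(sn,be^{\mp\varepsilon})^q\le n^{-p}$ for all $n\ge n_1^2$ and all admissible sizes.*

*Proof. First step: one change of scale.* We will find $\alpha\in(0,1]$, depending only on $q$ and $\gamma$, with the following property. Let $n\ge n_1$, and let $b'=be^{\mp\tau}$ with $\tau\ge0$. Suppose that $\mathbb E\Delta^\pm(sn,b')^q\le n^{-p}$ for some admissible size $M$. Then, for all $\lambda\in[n^{\alpha/3},n^\alpha]$ and all admissible sizes,
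$$\mathbb E\,\Delta^\pm\big(s\lambda n,\,b'e^{\mp1/\log\lambda}\big)^q\le(\lambda n)^{-p}.\tag{4.2}$$

Put $\ell=sn$ and $L=\lambda\ell$, and let $\Delta$ be the defect in (4.2). Apply Lemma 4.1, with $b'$ in place of $b$, to the set $\mathcal Z$ of lattice points in $\Lambda_{2L+\ell}$. This set has $O(\lambda^2)$ points. The squares $\Lambda_{\ell/8}(z)$ cover $\Lambda_{2L}$, and the squares $\Lambda_{4\ell}(z)$ lie in $\Lambda_{3L}$. By Lemma 2.4(3),
$$m:=\mathbb EY_z^q\le Cn^{-p}.$$

Define
$$V_z=\lambda^{-\xi Q}\exp\big(\xi(g_R(z)-g_{3L}(0))\big).$$
By (2.4), the variables $g_\ell(z)-g_R(z)$ and $g_L(0)-g_{3L}(0)$ have variance $O(\log\log\lambda)$. Hence, with overwhelming probability in $\lambda$, we have $w_\ell(z)/w_L(0)\le\lambda^\kappa V_z$ for all $z\in\mathcal Z$. Since $4\kappa q=p$, there is an event $E$ of overwhelming probability on which
$$\Delta^q\le C\lambda^p(1+\nu)^q\sum_zV_z^qY_z^q.\tag{4.3}$$
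Also, (2.4) and (2.5) give
$$\sum_z\mathbb EV_z^q\le\lambda^{2-\xi Qq+\xi^2q^2/2+o(1)}=\lambda^{-4p+o(1)}.\tag{4.4}$$

Let $\nu_z$ count the bad points $z'$ for which $\Lambda_R(z')$ is disjoint from $\Lambda_R(z)$. Then $1+\nu\le C(\log\lambda)^{12}+\nu_z$. The variable $V_z$ uses only noise at times before $\Lambda_R(z)$. Consequently, $Y_z$ is independent of the pair $(V_z,\nu_z)$.

Markov's inequality gives $\mathbb P(\nu_z>0)\le C\lambda^{2+2\kappa q}m$. Both $\nu_z$ and $\mathbb EV_z^{2q}$ are bounded by powers of $\lambda$. By the Cauchy–Schwarz inequality,
$$\sum_z\mathbb E[V_z^q\nu_z^q]\le C\lambda^{C_1}m^{1/2},$$
where $C_1>0$ depends only on $q$ and $\gamma$. Choose $\alpha=\min\big(1,p/(2C_1+8p)\big)$, so that the right side is at most $C\lambda^{-4p}$. Combining this with (4.3) and (4.4),
$$\mathbb E[\Delta^q\mathbf 1_E]\le\lambda^{-3p+o(1)}n^{-p}\le\tfrac12(\lambda n)^{-p}.$$

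For the complement of $E$, use assumption 2, monotonicity in $b$ and Hölder's inequality:
$$\mathbb E[\Delta^q\mathbf 1_{E^c}]\le\big(C_0(\lambda n)^{C_0}\big)^{q/q'}\,\mathbb P(E^c)^{1-q/q'}.$$
Since $\lambda\ge n^{\alpha/3}$, this decays faster than any power of $n$. So (4.2) holds once $n_0$ is large.

*Second step: iteration.* In $k$ steps we can reach every $n$ in the interval $\big[n_1^{(1+\alpha/3)^k},n_1^{(1+\alpha)^k}\big]$. Since $(1+\alpha/3)^2\le1+\alpha$, these intervals cover $[n_1^2,\infty)$. The total change in $\log b$ is at most
$$\frac3{\alpha\log n_1}\sum_{k\ge0}(1+\alpha/3)^{-k},$$
which is less than $\varepsilon$ for large $n_0$. $\square$

**Corollary 4.3.** *For each allowed $q$ there are $b_+,b_->0$ such that $\mathbb E\Delta^\pm(\ell,b_\pm)^q\le\ell^{-p}$ for all large $\ell$ and all admissible sizes. For each fixed $b>0$, the moments $\mathbb E\Delta^\pm(\ell,b)^q$ are bounded uniformly over large $\ell$ and admissible sizes.*

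*Proof.* Let $\Theta_\ell$ be the normalized diameter in Lemma 2.4(1), and fix an allowed $q'>q$. We have $\Delta^-(\ell,b)\le\Theta_\ell$ for every $b$. For $b\le1$, straight segments give $\Delta^+(\ell,b)\le3\ell\,w_\ell(0)^{-1}\sup_{\Lambda_\ell}e^{\xi X}$. By Lemmas 2.2 and 2.4 and by (2.4), assumption 2 of Proposition 4.2 therefore holds with $s=1$, uniformly in these $b$.

Take the corresponding $n_0$ for $\varepsilon=1$, and fix a size admissible for $n_0$. At this fixed scale, $\Delta^+(n_0,b)\to0$ almost surely as $b\to0$. Also $\Delta^-(n_0,b)\to0$ almost surely as $b\to\infty$. Indeed, $e^{\xi X}$ is bounded below on $\Lambda_{2n_0}$, and $D(\cdot,\cdot;\Lambda_{3n_0})$ is uniformly continuous on $\Lambda_{n_0}$. By dominated convergence, assumption 1 holds for a suitable $b$, for each sign. This proves the first claim.

The second claim follows from $\Delta^-\le\Theta_\ell$ and $\Delta^+(\ell,b)\le(b/b_+)\big(\Theta_\ell+\Delta^+(\ell,b_+)\big)$. $\square$

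## 5. Identification of a mesoscopic limit

We use the following form of the uniqueness theorem, in which only deterministic shifts of the noise need to be checked. It is analogous to Shamov's characterization of multiplicative chaos [Sha], and is deduced from [GM1] in the Appendix. Throughout this section, $\mathsf W$ is a planar white noise and $\mathsf h=\mathsf h[\mathsf W]$.

**Lemma 5.1.** *Let $F(\mathsf W)$ be a continuous length metric on the plane, depending measurably on $\mathsf W$. Suppose that each of the following relations holds almost surely:*

1. *$A^{-1}D_{\mathsf h}\le F(\mathsf W)\le AD_{\mathsf h}$, for a deterministic constant $A$;*
2. *$F(\mathsf W+\phi)=e^{\xi\mathsf h[\phi]}\cdot F(\mathsf W)$, for each $\phi\in C_c^\infty(\mathbb R^2)$;*
3. *$F(\mathsf W(\cdot+z))=e^{-\xi\mathsf g_1(z)}F(\mathsf W)(\cdot+z,\cdot+z)$, for each dyadic point $z$.*

*Then $F(\mathsf W)=\mathfrak cD_{\mathsf h}$ for a deterministic $\mathfrak c>0$.*

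**Proposition 5.2.** *There are $\mathfrak c>0$ and a sequence $\ell\to\infty$ along which both $\Delta^\pm(\ell,1/\mathfrak c)$ tend to zero in probability, in the standard systems of size $\lceil\ell^2\rceil$.*

*Proof.* Take $\ell$ of the form $2\pi2^k$. Then for each dyadic $z$, translation by $\ell z$ maps a standard system to a system when $k$ is large.

A system *driven by $\mathsf W$* is a standard system of size $\lceil\ell^2\rceil$, sampled from its conditional law given that $\ell W(\ell\cdot)=\mathsf W$ on $\Lambda_{\sqrt\ell}$. Put
$$\hat h_\ell=h(\ell\cdot)-g_\ell(0),\qquad \hat d_\ell=d(\ell\cdot,\ell\cdot)/w_\ell(0).$$
By Lemma 2.3 with $R=\ell^{3/2}$,
$$\hat h_\ell-\mathsf h\to0\quad\text{locally uniformly, in probability.}\tag{5.1}$$
Hence, on bounded sets, lengths for $D(\ell\cdot,\ell\cdot)/w_\ell(0)$ agree with $D_{\mathsf h}$-lengths up to a factor $1+o(1)$.

*First step: tightness.* Apply Corollary 4.3 at scale $K\ell$, where $K$ is fixed. The ratio $w_{K\ell}(0)/w_\ell(0)$ is tight. Thus, uniformly over $u,v\in\Lambda_K$, with errors tending to zero in probability,
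$$b_+\hat d_\ell(u,v)\le D_{\mathsf h}(u,v;\Lambda_{2K})+o(1),$$
$$b_-\hat d_\ell(u,v)\ge\min\big(D_{\mathsf h}(u,v),D_{\mathsf h}(u,\partial\Lambda_K)\big)-o(1).$$
By scaling, $D_{\mathsf h}(\Lambda_1,\partial\Lambda_K)\to\infty$ as $K\to\infty$, so closed $D_{\mathsf h}$-balls are compact.

The upper bound and the triangle inequality give tightness of $\hat d_\ell$ for local uniform convergence. Along a subsequence, $(\mathsf W,\hat d_\ell)$ converges in law to a pair $(\mathsf W,\widetilde D)$, and
$$A^{-1}D_{\mathsf h}\le\widetilde D\le AD_{\mathsf h}\tag{5.2}$$
for a deterministic $A$. Here and below, measurable functions of $\mathsf W$ may be included in the joint convergence, because the law of $\mathsf W$ is fixed.

The metric $\widetilde D$ has compact closed balls. It has midpoints, obtained as limits of approximate midpoints for $\hat d_\ell$. Hence it is a geodesic metric.

*Second step: locality in the limit.* Suppose that two sequences of systems satisfy the hypotheses of Proposition 3.2 on $\ell U$, where $U$ is an open square with dyadic center. Suppose also that their rescaled metrics converge jointly to $\widetilde D,\widetilde D'$, and that the difference of their rescaled fields converges locally uniformly in $U$ to $f$. Then
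$$\widetilde D'(\cdot,\cdot;U)=(e^{\xi f}\cdot\widetilde D)(\cdot,\cdot;U).\tag{5.3}$$
Indeed, the rescaled maps $\Phi$ converge to the identity in $C^1$. On compact subsets of $U$, they match $e^{\xi f}\cdot\hat d_\ell$-lengths with $\hat d'_\ell$-lengths up to a factor $1+o(1)$. Now use a Skorokhod representation, apply Lemma 2.1, and exhaust $U$ by smaller squares.

*Third step: conditional independence.* Let $U_1,\dots,U_m$ be disjoint open squares. Let $\mathsf W^i$ equal $\mathsf W$ on $U_i$, and a fresh independent white noise elsewhere. Take systems driven by each $\mathsf W^i$, with independent extra randomness. Along a further subsequence, all the rescaled metrics converge jointly. Call the new limits $\widetilde D^i$.

The pairs $(\mathsf W^i,\widetilde D^i)$ and the restriction of $\mathsf W$ to the complement of $\bigcup U_i$ are mutually independent, because this holds before taking the limit. Conditioning on $\mathsf W$ amounts to conditioning on that restriction and on one function of each pair. So the pairs are also conditionally independent given $\mathsf W$.

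Apply (5.3) on squares with dyadic centers that cover $U_i$. This gives
$$\widetilde D(\cdot,\cdot;U_i)=\big(e^{\xi(\mathsf h-\mathsf h[\mathsf W^i])}\cdot\widetilde D^i\big)(\cdot,\cdot;U_i).$$
Therefore the internal metrics of $\widetilde D$ on disjoint open squares are conditionally independent given $\mathsf W$.

*Fourth step: measurability.* We use an Efron–Stein argument, following [GM2]. Fix $u,v$, and choose a $\widetilde D$-geodesic $P$ between them. Given $\delta>0$, Fubini's theorem provides a deterministic translate of the square grid of mesh $\delta$ on whose lines $P$ almost surely spends zero length.

By (5.2), $P$ lies in the compact set $\mathcal B=\{D_{\mathsf h}(u,\cdot)\le A^2D_{\mathsf h}(u,v)\}$. Consider the paths in $\mathcal B$ from $u$ to $v$ that have finite $D_{\mathsf h}$-length and spend zero $D_{\mathsf h}$-length on the grid lines. This class is determined by $\mathsf W$ and contains $P$. Hence $\widetilde D(u,v)$ is the minimum over this class of the sum of the lengths spent in the open grid squares. Given $\mathsf W$, it is thus a function of finitely many independent internal metrics.

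Let $l_U$ be the $\widetilde D$-length that $P$ spends in a grid square $U$. Since $P$ is a geodesic, $l_U\le A\operatorname{diam}(U;D_{\mathsf h})$. By (5.2), resampling the internal metric in $U$ increases the minimum by at most $A^2l_U$. The Efron–Stein inequality gives
$$\operatorname{Var}\big(\widetilde D(u,v)\mid\mathsf W\big)\le A^4\,\mathbb E\Big[\sum_Ul_U^2\,\Big|\,\mathsf W\Big]\le A^6D_{\mathsf h}(u,v)\max_{U\cap\mathcal B\ne\emptyset}\operatorname{diam}(U;D_{\mathsf h}).$$
The right side tends to zero with $\delta$. Thus $\widetilde D=F(\mathsf W)$ for a measurable $F$. It follows that $\hat d_\ell\to F(\mathsf W)$ in probability along the subsequence of the first step; see [DFGPS, Lemma 1.3].

*Fifth step: symmetries.* For $\phi\in C_c^\infty$, take systems driven by $\mathsf W+\phi$. By the Cameron–Martin theorem, their laws have densities bounded in $L^2$ with respect to those of standard systems, and their rescaled metrics converge to $F(\mathsf W+\phi)$. On each square $\Lambda_{K\ell}$, their noises differ from the original ones by $\ell^{-1}\phi(\cdot/\ell)$. So the variant in Proposition 3.2 applies, and (5.3) gives condition 2 of Lemma 5.1.

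For dyadic $z$, compare the original system translated by $\ell z$ with a system driven by $\mathsf W(\cdot+z)$. Their noises agree on each $\Lambda_{K\ell}$ when $\ell$ is large. Since $\mathsf h[\mathsf W(\cdot+z)]=\mathsf h(\cdot+z)-\mathsf g_1(z)$, (5.3) gives condition 3.

Lemma 5.1 now shows that $\hat d_\ell\to\mathfrak cD_{\mathsf h}$ in probability. Pass to a subsequence along which this convergence and (5.1) hold almost surely. Take pairs of points that nearly attain the supremum in $\Delta^\pm(\ell,1/\mathfrak c)$. After rescaling and a further extraction, they converge to some $u,v\in\overline\Lambda_1$. By Lemma 2.1, the normalized $d_1$-term has limsup at most $D_{\mathsf h}(u,v;\Lambda_3)$, and the normalized $d_2$-term has liminf at least this same quantity. Hence both defects tend to zero. $\square$

## 6. Proof of the theorems

**6.1. Theorem 1.2.** Fix $\varepsilon>0$ and allowed exponents $q<q'$. Let $\mathfrak c$ be the constant of Proposition 5.2.

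*First step: the sharp constant at all scales.* By Corollary 4.3, there is $C_0$ such that $\mathbb E\Delta^\pm(\ell,1/\mathfrak c)^{q'}\le C_0$ for all large $\ell$ and all admissible sizes. Take $n_0$ from Proposition 4.2, and increase it so that this bound holds for $\ell\ge n_0$.

By Proposition 5.2 and uniform integrability, there is $\ell_1\ge n_0$ such that $\mathbb E\Delta^\pm(\ell_1,1/\mathfrak c)^q\le n_0^{-p}$ for both signs, in the system of size $\lceil\ell_1^2\rceil$. Apply Proposition 4.2 with $n_1=n_0$ and $s=\ell_1/n_0$. For all large $\ell$ and all admissible sizes, we obtain
$$\mathbb E\,\Delta^\pm(\ell,e^{\mp\varepsilon}/\mathfrak c)^q\le C_\varepsilon\ell^{-p}.\tag{6.1}$$

*Second step: the macroscopic scale.* Consider the standard system of size $N$. Put $\lambda=N^\delta$, $\ell=N/\lambda$ and $M=\lceil\ell^2\rceil$. Choose $\delta\in(0,1/2)$ so small that $\lambda^{3+2\kappa q}\ell^{-p}\to0$.

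Fix $K$. Apply Lemma 4.1 on the cylinder, with $b=e^{\mp\varepsilon}/\mathfrak c$, to a set of $O_K(\lambda^2)$ lattice points whose squares cover $\{|t|\le KN\}$. By (6.1) and Lemma 2.4(3), with probability tending to one no point is bad. By (2.4) and (2.5),
$$\mathbb E\sum_{z\in\mathcal Z}\big(N^{-\xi Q}w_\ell(z)\big)^q\le C_K\lambda^{-4p}\to0.$$
So the additive error in Lemma 4.1 is $o(N^{\xi Q})$ in probability.

The field $h(N\cdot)$ has the law (1.1) for every $N$. We may therefore couple all the systems so that this field is the same for all $N$, and from now on we denote it by $h$. Put $\mathcal D_N=\mathfrak c^{-1}N^{1-\xi Q}D_N$. By the scaling of the LQG metric, simultaneously for all paths $P\subset\{|t|\le K\}$ with endpoints $u,v$,
$$\mathcal D_N(u,v)\le e^{2\varepsilon}\operatorname{len}(P;D_h)+o(1),\qquad D_h(u,v)\le e^{2\varepsilon}\operatorname{len}(P;\mathcal D_N)+o(1).\tag{6.2}$$

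*Third step: localization.* The $D_h$-distances across the strips $\{k\le t\le k+1\}$, $k\in\mathbb Z$, form a stationary sequence of positive random variables. Their sums therefore diverge almost surely in both directions. Hence, for a fixed compact set $\mathcal K\subset\mathcal C$, the $D_h$-distance from $\mathcal K$ to $\{|t|=K\}$ tends to infinity with $K$.

It follows that, with probability close to one when $K$ is large, nearly minimizing $D_h$-paths between points of $\mathcal K$ stay in $\{|t|<K\}$. By (6.2), the same holds for $\mathcal D_N$ when $N$ is large. Thus, uniformly on $\mathcal K\times\mathcal K$,
$$e^{-2\varepsilon}D_h-o(1)\le\mathcal D_N\le e^{2\varepsilon}D_h+o(1).$$
Since $\varepsilon$ is arbitrary, the metrics converge. The statement about Fourier coefficients follows from Lemma 3.1 with $\eta=N$. $\square$

**6.2. Theorem 1.1.** Let $\beta=2$. It remains to show that, in the coupling of Theorem 1.2, the measures $\mu_N$ converge to the chaos of the same field $h$. Fix a continuous, compactly supported function $\phi\ge0$.

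We use two results of [BF]. By their Theorem 1.1, $\mu_N(\phi)$ converges in law to $\mu_h(\phi)$. The means are equal, so this sequence is uniformly integrable.

Next, let $A_N$ be a real linear combination of finitely many Fourier coefficients of $\sqrt2\log|\det(U_t-e^{i\theta})|$, at finitely many times. Let $A$ be the same combination for $h$. The Fisher–Hartwig asymptotics [BF, Theorem 1.2], with one singularity, give
$$\mathbb E\big[\mu_N(\phi)e^{A_N}\big]\longrightarrow\int\phi(z)\,e^{\frac12\operatorname{Var}A+\gamma\operatorname{Cov}(A,h(z))}dz=\mathbb E\big[\mu_h(\phi)e^A\big].$$
This is convergence of Laplace transforms under the measures weighted by $\mu_N(\phi)$. It therefore extends to bounded continuous functions of finitely many coefficients in place of the exponential.

Let $(h,\mathfrak m)$ be a subsequential limit in law of $(h,\mu_N(\phi))$. By Theorem 1.2 and uniform integrability, $\mathbb E[\mathfrak m\mid h]=\mu_h(\phi)$. But $\mathfrak m$ has the same law as $\mu_h(\phi)$. The equality case of Jensen's inequality for the function $e^{-x}$ then forces $\mathfrak m=\mu_h(\phi)$. Thus $\mu_N(\phi)\to\mu_h(\phi)$ in probability, which proves the joint convergence. $\square$

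**6.3. Proposition 1.3.** When $a=0$, the weight $\mathsf w=|Z_t(e^{i\theta})|^{\sqrt\beta\xi}$ is continuous and vanishes on the graph of $\theta_j$. Take $t_0<t_1$, lift $\theta_j$ to the real line, and suppose by symmetry that $\theta_j(t_1)\ge\theta_j(t_0)$. Define
$$y(t)=\min\Big(\theta_j(t_1),\ \max_{[t_0,t]}\theta_j\Big).$$
This function is continuous and monotone. Its graph is therefore a rectifiable path from $(t_0,\theta_j(t_0))$ to $(t_1,\theta_j(t_1))$.

The measure $dy$ is supported on $\{y=\theta_j\}$, where the weight vanishes. Hence the weighted length of this path is at most
$$\int_{t_0}^{t_1}\mathsf w(t,y(t))\,dt\le C_N(t_1-t_0)\big(\operatorname{osc}_{[t_0,t_1]}\theta_j\big)^{\sqrt\beta\xi}.$$
Apply this bound on each interval of a partition of a given time interval, and let the mesh tend to zero. The total length tends to zero. $\square$

## Appendix

**Proof of Lemma 2.1.** The same argument proves both inequalities. Take a nearly minimizing path for the right side. If that side is finite, the path has bounded unweighted length, because the weights are bounded below on $\overline V$. Cut it into $O(1/\delta)$ pieces of unweighted length at most $\delta$. Replace each piece by a nearly minimizing path for the other unweighted metric, adjusting the two extreme endpoints.

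By continuity of $d$ and local uniform convergence, all these pieces have Euclidean diameter tending to zero as $n\to\infty$ and then $\delta\to0$. So the new path lies in the required open set, and the weight is nearly constant on each piece. For fixed $\delta$ the number of pieces is bounded, so the total error caused by changing the metric tends to zero as $n\to\infty$. Now let $\delta\to0$. $\square$

**Proof of Lemma 5.1.** We construct a weak LQG metric $F^*$ with $F^*(\mathsf h)=F(\mathsf W)$. We will use the following consequence of Lusin's theorem: if white noises $\mathsf W^n$ converge in probability to $\mathsf W$ in $H^{-2}_{\rm loc}$, then $F(\mathsf W^n)\to F(\mathsf W)$ in probability. In particular, condition 3 extends to every $z\in\mathbb R^2$.

*First step: approximation by deterministic metrics.* Let $\psi_n\ge0$ be standard compactly supported mollifiers. Let $\Xi_n$ be centered stationary Gaussian fields, independent of $\mathsf W$, with spectral densities $1-|\widehat\psi_n|^2$. Then
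$$\mathsf W^n=\mathsf W*\psi_n+\Xi_n$$
is a white noise, and $\mathsf W^n\to\mathsf W$ in probability.

The continuous function
$$f_n=\mathsf h[\mathsf W*\psi_n]=\mathsf h*\psi_n-(\mathsf g_1*\psi_n)(0)$$
depends linearly on $\mathsf W$. Put $\mathcal G_n=e^{-\xi f_n}\cdot F(\mathsf W^n)$. For $\phi\in C_c^\infty$, condition 2 applied to $\phi*\psi_n$ shows that $\mathcal G_n$ is almost surely unchanged when $\mathsf W$ is replaced by $\mathsf W+\phi$. These shifts are dense in the Cameron–Martin space. By the Gaussian zero-one law [Bog, Section 2.5], $\mathcal G_n$ is a function of $\Xi_n$ alone.

Since $(\mathsf g_1*\psi_n)(0)\to0$, we have $e^{\xi\mathsf h*\psi_n}\cdot\mathcal G_n\to F(\mathsf W)$ in probability. Pass to an almost surely convergent subsequence, and use Fubini's theorem to fix a realization of $(\Xi_n)$. We obtain *deterministic* continuous length metrics $\mathcal G_n$ such that, almost surely,
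$$e^{\xi\mathsf h*\psi_n}\cdot\mathcal G_n\longrightarrow F(\mathsf W)\quad\text{locally uniformly.}$$

*Second step: the axioms.* On this almost sure event, Lemma 2.1 applies simultaneously to all fields $g=\mathsf h+f$ with $f$ continuous. For every open set $U$ and all $u,v\in U$, it gives
$$\big(e^{\xi f}\cdot F(\mathsf W)\big)(u,v;U)=\inf_{V\Subset U}\ \limsup_n\ \big(e^{\xi g*\psi_n}\cdot\mathcal G_n\big)(u,v;V).\tag{A.1}$$
The infimum may be restricted to a countable exhaustion of $U$.

For an arbitrary distribution $g$, define $F^*(g)$ at rational pairs by the right side of (A.1) with $U=\mathbb R^2$. Extend it by continuity if this gives a continuous metric, and use the Euclidean metric otherwise. The map $F^*$ is measurable. Almost surely, $F^*(\mathsf h+f)=e^{\xi f}\cdot F(\mathsf W)$ for every continuous $f$.

After enlarging the probability space, any whole-plane GFF plus a continuous function can be written as $\mathsf h[\mathsf W]+f$. Axioms I and III follow at once. Axiom II holds because the right side of (A.1) depends only on $g|_U$. Axiom IV follows from condition 3 and the identity $\mathsf h(\cdot+z)=\mathsf h[\mathsf W(\cdot+z)]+\mathsf g_1(z)$. Axiom V follows from condition 1 and the exact scaling of $D_{\mathsf h}$.

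By the uniqueness theorem, $F(\mathsf W)=F^*(\mathsf h)=\mathfrak cD_{\mathsf h}$. $\square$

## References

[AL] A. Adhikari, B. Landon, *Local law and rigidity for unitary Brownian motion*, Probab. Theory Related Fields 187 (2023).

[Bog] V. I. Bogachev, *Gaussian Measures*, American Mathematical Society, 1998.

[Bou] P. Bourgade, *Extreme gaps between eigenvalues of Wigner matrices*, J. Eur. Math. Soc. 24 (2022).

[BDHK] P. Bourgade, G. Dubach, L. Hartung, A. Keles, *Fisher–Hartwig asymptotics for non-Hermitian random matrices*, preprint, 2025.

[BEYY] P. Bourgade, L. Erdős, H.-T. Yau, J. Yin, *Fixed energy universality for generalized Wigner matrices*, Comm. Pure Appl. Math. 69 (2016).

[BF] P. Bourgade, H. Falconet, *Liouville quantum gravity from random matrix dynamics*, arXiv:2206.03029.

[CéL] E. Cépa, D. Lépingle, *Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited*, ESAIM Probab. Stat. 5 (2001).

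[CiL] G. Cipolloni, B. Landon, *Gaussian multiplicative chaos for i.i.d. matrices*, arXiv:2605.29962.

[DDDF] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, *Tightness of Liouville first passage percolation for $\gamma\in(0,2)$*, Publ. Math. IHÉS 132 (2020).

[DG1] J. Ding, E. Gwynne, *The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds*, Comm. Math. Phys. 374 (2020).

[DG2] J. Ding, E. Gwynne, *Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity*, arXiv:2108.12060.

[DZ] J. Ding, F. Zhang, *Non-universality for first passage percolation on the exponential of log-correlated Gaussian fields*, arXiv:1506.03293.

[DFGPS] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, *Weak LQG metrics and Liouville first passage percolation*, Probab. Theory Related Fields 178 (2020).

[For] P. J. Forrester, *Log-Gases and Random Matrices*, Princeton University Press, 2010.

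[FS] J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Comm. Math. Phys. 88 (1983).

[GM1] E. Gwynne, J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$*, Invent. Math. 223 (2021).

[GM2] E. Gwynne, J. Miller, *Local metrics of the Gaussian free field*, Ann. Inst. Fourier 70 (2020).

[HL] J. Huang, B. Landon, *Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials*, Probab. Theory Related Fields 175 (2019).

[Kah] J.-P. Kahane, *Sur le chaos multiplicatif*, Ann. Sci. Math. Québec 9 (1985).

[Kel] A. Keles, *Non-intersecting Brownian motions and Gaussian multiplicative chaos*, arXiv:2508.11505.

[LN] G. Lambert, J. Najnudel, *Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E*, 2024.

[LG] J.-F. Le Gall, *Uniqueness and universality of the Brownian map*, Ann. Probab. 41 (2013).

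[LZ] T. Lyons, W. Zheng, *A crossing estimate for the canonical process on a Dirichlet space and a tightness result*, Astérisque 157–158 (1988).

[Mie] G. Miermont, *The Brownian map is the scaling limit of uniform random plane quadrangulations*, Acta Math. 210 (2013).

[MS] J. Miller, S. Sheffield, *Liouville quantum gravity and the Brownian map I, II*, Invent. Math. 219 (2020); Ann. Probab. 49 (2021).

[NSW] M. Nikula, E. Saksman, C. Webb, *Multiplicative chaos and the characteristic polynomial of the CUE: the $L^1$-phase*, Trans. Amer. Math. Soc. 373 (2020).

[OA] OpenAI, *Metric-measure limits of subcritical FK and spanning-tree planar maps*, preprint, 2026, github.com/openai/math.

[Sha] A. Shamov, *On Gaussian multiplicative chaos*, J. Funct. Anal. 270 (2016).

[Spo] H. Spohn, *Dyson's model of interacting Brownian motions at arbitrary coupling strength*, Markov Process. Related Fields 4 (1998).

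[Web] C. Webb, *The characteristic polynomial of a random unitary matrix and Gaussian multiplicative chaos: the $L^2$-phase*, Electron. J. Probab. 20 (2015).
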